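# The limiting eigenvalue distribution of non-Hermitian random Toeplitz matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_N=(a_{j-k})$ be an $N\times N$ Toeplitz matrix whose $2N-1$ diagonals are i.i.d. real or complex random variables of variance one. We prove that the empirical eigenvalue distribution of $T_N/\sqrt N$ converges in probability to a deterministic measure on $\mathbb C$ that does not depend on the entry law. No density or higher moment is assumed, so random signs are included. The limit is unchanged by an arbitrary periodic mean, such as a checkerboard pattern.

## 1. Introduction

A basic question about a patterned random matrix is whether it has a limiting spectral distribution. Bai [2] posed it for Toeplitz matrices in 1999. For *symmetric* Toeplitz matrices it was answered by Bryc, Dembo and Jiang [4] and by Hammond and Miller [8]. Sen and Virág [16] showed that this limit has a bounded density. Many other Hermitian patterns have since been treated, including the checkerboard ensembles of Burkhardt et al. [5], in which a periodic mean splits a few large eigenvalues from the bulk.

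Without symmetry, the Toeplitz problem has remained open, to my knowledge even for Gaussian entries. It is recorded as unsolved by Mukherjee [15] and by Adhikari, Bose and Maurya [1, §1.4]. The best known results give convergence of $*$-moments and a description of the $*$-limit [1, 3]. They do not determine the eigenvalue distribution of a non-normal matrix. The circular law [18] and its recent extensions [9, 10] concern models built from matrices with independent entries or independent pairs of entries. In a Toeplitz matrix, the first and last rows determine everything.

For an $n\times n$ matrix $A$, let $\mu_A$ and $\nu_A$ be the empirical distributions of its eigenvalues and of its singular values $s_1\ge\dots\ge s_n$. Throughout, the $\xi_l$, $l\in\mathbb Z$, are independent copies of a complex random variable $\xi$ with
$$\mathbb E\xi=0,\qquad \mathbb E|\xi|^2=1 .$$
Let $(w_l)$ be a fixed periodic complex sequence, and put
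$$a_l=\xi_l+w_l,\qquad T_N=(a_{j-k})_{0\le j,k<N},\qquad X_N=T_N/\sqrt N .$$

**Theorem 1.1.** *There is a probability measure $\mu$ on $\mathbb C$, independent of the law of $\xi$ and of $w$, such that $\mu_{X_N}\to\mu$ weakly in probability. It is given by*
$$\mu=\frac1{2\pi}\Delta U,\qquad U(z)=\int\log s\,d\nu_z(s),$$
*where $\nu_z$ is the limit of $\nu_{X_N-z}$, described in (3.1). The measure $\mu$ is rotation invariant, has no atoms, and has unbounded support.*

For $w_l=\mathbf 1_{k\mid l}$, the mean of $T_N$ is the rank-$k$ checkerboard matrix of [5]. There it is removed from the bulk by a rank inequality. No such inequality holds for the eigenvalues of non-Hermitian matrices.

The proof also gives a Wegner-type estimate, valid for discrete entries, that controls all but $n^\varepsilon$ singular values. Write $T(b)=(b_{j-k})$ and $\mathcal N(A,\eta)=\#\{i:s_i(A)\le\eta\}$.

**Theorem 1.2.** *Let $\varepsilon>0$, and let $B$ be a deterministic $n\times n$ Toeplitz matrix with $\|B\|_{HS}^2\le C_Bn$. Then for all $\eta>0$,*
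$$\mathbb E\,\mathcal N\big(n^{-1/2}T(\xi)+B,\ \eta\big)\le C\,(n\eta^{1/10}+n^\varepsilon),$$
*where $C$ depends only on $\varepsilon$, $C_B$ and the law of $\xi$.*

**Method.** By Girko's Hermitization, the task is to prove $N^{-1}\log|\det(X_N-z)|\to U(z)$. The difficulty is the lower bound, which we prove in three steps.

1. In the Fourier basis, a Toeplitz matrix is close to block diagonal. This gives Theorem 1.2 and the limit of a regularized determinant (§§2–3).
2. A discrete maximum principle for Hankel determinants shows that, with probability close to one, some minor of bounded codimension has the right size (§4).
3. We show that this size is not lost in the last few rows (§§5–7). A loss would force a rational curve, formed from resolvent entries as $z$ varies, to be exponentially close to many transversal hypersurfaces at once. A theorem of Demailly on jet differentials rules this out.

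Step 3 averages over $z$. It gives no rate of convergence and no invertibility bound at a prescribed $z$.

Besides classical facts, we use the following two results.

**Theorem A** (Demailly [7, Theorem 2.37 and Corollary 2.38]). *Let $Y$ be a smooth complex projective variety of dimension $d$, and let $F$ be a $\mathbb Q$-divisor with $K_Y+F$ ample. For $k$ large, and then $m$ large and sufficiently divisible,*
$$H^0\big(Y,E^{GG}_{k,m}T_Y^*\otimes\mathcal O(\tau F)\big)\ne0,\qquad \tau=\frac m{kd}\Big(1+\frac12+\dots+\frac1k\Big).$$

Here $E^{GG}_{k,m}T_Y^*$ is the vector bundle of Green–Griffiths jet differentials. In local coordinates $f_1,\dots,f_d$, its sections are polynomials with regular coefficients in the derivatives $f_i^{(l)}$, $1\le l\le k$, along a curve. They are homogeneous of degree $m$ when $f_i^{(l)}$ has weight $l$.

**Theorem B** (Razborov–Viola; Meka–Nguyen–Vu [14, Theorems 1.3 and 1.6]). *Suppose a real multilinear polynomial of degree $D$ in independent uniform signs has $R$ monomials of degree $D$, on disjoint sets of variables, with coefficients of modulus at least $1$. Then the probability that it lies in a given unit interval is at most $\epsilon_D(R)$, where $\epsilon_D(R)\to0$ as $R\to\infty$.*

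We write $e(t)=e^{2\pi it}$, and "whp" means with probability tending to one. We fix $\rho\in(0,1)$ such that
$$\mathbb P(|\xi-u|\ge\rho)\ge\rho\qquad\text{for all }u\in\mathbb C. \tag{1.1}$$

## 2. Small singular values

### 2.1. The Fourier basis

In this section, index rows and columns by $j\in\{-\frac{n-1}2,\dots,\frac{n-1}2\}$. For $0\le p<n$ let $f_p(j)=n^{-1/2}e(-jp/n)$. For $T=T(b)$ put $\hat T_{pq}=f_p^*Tf_q$. Summing along diagonals gives
$$\hat T_{pq}=\sum_{|l|<n}b_l\,e\Big(\frac{l(p+q)}{2n}\Big)\,\sigma_{p-q}(l/n),\qquad \sigma_d(u)=\frac{\sin(\pi d(1-|u|))}{n\sin(\pi d/n)}, \tag{2.1}$$
with $\sigma_0(u)=1-|u|$. In particular, $\hat T$ is complex symmetric. Write $\hat T_I$ for its principal submatrix on an interval $I$.

The next lemma is the observation behind fast Toeplitz solvers such as [13].

**Lemma 2.1.** *Partition $\{0,\dots,n-1\}$ into $k$ intervals $I$ of length at most $M$. For every integer $P\ge1$,*
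$$\hat T=\bigoplus_I\hat T_I+R+E,\qquad \operatorname{rank}R\le CPk\log(2M),\qquad \|E\|_{HS}\le2^{-P}\|T\|_{HS}.$$

*Proof.* The commutator of $T$ with the cyclic shift is supported on one row and one column. So with $\omega_p=e(p/n)$, the matrix $((\omega_p-\omega_q)\hat T_{pq})$ has rank at most two.

Cut each $I$ into $O(\log 2M)$ subintervals $I'$, shrinking geometrically towards its ends, with points $p'\in I'$ such that
$$x=\frac{\omega_p-\omega_{p'}}{\omega_{p'}-\omega_q}\quad\text{satisfies}\quad |x|\le\tfrac12\qquad(p\in I',\ q\notin I).$$
On $I'\times I^c$, replace $(\omega_p-\omega_q)^{-1}$ by $(\omega_{p'}-\omega_q)^{-1}\sum_{i<P}(-x)^i$. This approximates that block of $\hat T$ by a matrix of rank at most $2P$, with relative error at most $2^{-P}$ in each entry. ∎

**Lemma 2.2.** *Let $A$ be a complex symmetric $m\times m$ matrix. Let $D$ be diagonal, with independent entries $d_p$ uniform on the disc of radius $m^{-5}$. Then $s_m(A+D)\ge m^{-8}/2$ with probability at least $1-m^{-2}$.*

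*Proof.* Let $G=(A+D)^{-1}$, and let $G^{(p)}$ be the inverse after deleting row and column $p$. By the Schur complement formula, $1/G_{pp}-d_p$ does not depend on $d_p$. Hence $\mathbb P(|G_{pp}|>m^7)\le m^{-4}$, and the same holds for each $G^{(p)}_{qq}$. Symmetry and Jacobi's identity give
$$G_{pq}^2=G_{pp}G_{qq}-G_{pp}G^{(p)}_{qq}.$$
So with probability at least $1-m^{-2}$, all entries of $G$ have modulus at most $2m^7$. ∎

### 2.2. One block

Fix $\varepsilon\in(0,1)$, and put $Q=\lceil n^\varepsilon\rceil$ and $J=\lceil20/\varepsilon\rceil$. Let $\mathcal R$ be the set of rationals with denominator at most $Q$. Call $I=\{p_0,\dots,p_0+m-1\}$ *admissible* if $\theta=p_0/n$ satisfies
$$\operatorname{dist}(\theta,\mathcal R)\ge m^{1+2\varepsilon}/n .$$
This forces $m\le n/2$. Put $L=\lfloor n/m^{1+\varepsilon}\rfloor$.

The following differencing argument is of the kind used in [12, 6]. The norm of a polynomial is the Euclidean norm of its coefficients.

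**Lemma 2.3.** *Let $c_1=\min(\varepsilon/2,1/(4J))$, and let $I$ be admissible with $m$ sufficiently large in terms of $\varepsilon$. If $\deg P<J$ and $m^{1/2}\le\|P\|\le m^{22}$, then $u_l=L^{-1/2}\operatorname{Re}\big(e(l\theta)P(l/L)\big)$ satisfies*
$$\sum_{0\le l<L}\operatorname{dist}(u_l,\mathbb Z)^2\ge m^{c_1}.$$

*Proof.* By Dirichlet's theorem, choose $q\le Q$ and $p$ with $|\theta-p/q|\le1/(qQ)$. Put $\lambda=L(\theta-p/q)$. Then $|\lambda|\ge m^\varepsilon/2$ and $q|\lambda|/L\le1/Q$.

On a residue class modulo $q$, $e(l\theta)$ is a constant multiple of $e(\lambda l/L)$. So for $D=\lceil23/\varepsilon\rceil$, the $D$-th differences of $u$ with step $q$ are at most $C\|P\|Q^{-D}\le1/4$.

Suppose the sum is less than $S=m^{c_1}$, and let $v_l$ be an integer nearest to $u_l$. There is an interval $I_0$ of at least $L/(CS)$ consecutive indices on which $|u_l-v_l|\le2^{-D-2}$. Within $I_0$, the $D$-th differences of $v$ with step $q$ are integers of modulus less than one, so they vanish. The same is then true for any step divisible by $q$.

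Choose a multiple $h$ of $q$ with $\big|h|\theta-p/q|-\frac14\big|\le1/Q$. Then $h\le L/|\lambda|$, and $\omega=e(h\theta)=\pm i+O(1/Q)$. Let $E$ be the shift by $h$, and set
$$\mathcal D=(E-1)^D(E-\bar\omega)^J .$$
Since $h=o(|I_0|)$, we have $\mathcal Dv=0$ on the first half $I_1$ of $I_0$. Also, $\mathcal D$ annihilates $e(-l\theta)\overline{P(l/L)}$. Therefore
$$\mathcal Du_l=\tfrac12L^{-1/2}e(l\theta)\tilde P(l/L),\qquad \tilde P=(\omega-1)^D(\omega-\bar\omega)^JP+o(\|P\|).$$
It follows that
$$L^{-1}\sum_{l\in I_1}|\tilde P(l/L)|^2=4\sum_{l\in I_1}|\mathcal D(u-v)_l|^2\le CS.$$

The points $l/L$, $l\in I_1$, span an interval of length at least $c/S$, and their number tends to infinity with $m$. By rescaling and equivalence of norms on polynomials of degree less than $J$, the left side is at least $cS^{-(2J-1)}\|P\|^2$. Thus $m\le CS^{2J}\le Cm^{1/2}$, a contradiction. ∎

**Lemma 2.4.** *If $I$ is admissible of length $m$, and $B'$ is any deterministic complex symmetric $m\times m$ matrix, then*
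$$\mathbb P\Big(s_m\big(n^{-1/2}\widehat{T(\xi)}_I+B'\big)\le m^{-9}\Big)\le C/m .$$

*Proof.* We may assume that $m$ is large. We show that adding the diagonal noise of Lemma 2.2 is almost undetectable.

*Reduction to a few linear statistics.* Partition $[-(n-1),-1]$ and $[0,n-1]$ into intervals $\beta$ of length between $L$ and $2L$, with left endpoints $l_\beta$. There are at most $Cm^2$ of them. For a sequence $b$, put
$$Z_\beta(b)=\Big(L^{-1/2}\sum_{l\in\beta}b_l\,e(l\theta)\Big(\frac{l-l_\beta}L\Big)^j\Big)_{0\le j<J}\in\mathbb C^J .$$
For $p,q\in I$, the coefficient of $b_l$ in (2.1) has the form $e(l\theta)\psi(l/n)$, with $|\psi^{(j)}|\le(Cm)^j$ on each side of $0$. Taylor expansion on each $\beta$ gives
$$n^{-1/2}\widehat{T(b)}_I=\mathcal LZ(b)+\mathcal E(b). \tag{2.2}$$
Here $\mathcal L$ is a linear map with bounded coefficients. Each entry of $\mathcal E(b)$ has the form $n^{-1/2}\sum_lb_lr_l$, with $|r_l|\le C(mL/n)^J\le Cm^{-20}$.

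*Smoothness of these statistics.* Let $Y_\beta=Z_\beta(\xi)+m^{-20}g_\beta$, with independent standard Gaussian vectors $g_\beta\in\mathbb C^J$. Let $\varrho$ be the density of $Y_\beta$ on $\mathbb R^{2J}$. With $\xi'$ an independent copy of $\xi$,
$$|\mathbb E\,e(\operatorname{Re}(y\xi))|^2\le\exp\big(-8\,\mathbb E\operatorname{dist}(\operatorname{Re}(y(\xi-\xi')),\mathbb Z)^2\big).$$
Multiply these bounds over $l\in\beta$, and apply Lemma 2.3 on an event of positive probability where $|\xi-\xi'|$ is bounded above and below. This gives $|\hat\varrho(t)|\le\exp(-cm^{c_1})$ for $m\le|t|\le m^{21}$. The Gaussian factor handles larger $t$. Hence $\int_{|t|\ge m}|\hat\varrho|$ is smaller than any negative power of $m$.

Let $\chi$ be a Schwartz function with $\hat\chi=1$ on the unit ball, and let $\chi_m(x)=m^{2J}\chi(mx)$. Then $\|\varrho-\varrho*\chi_m\|_\infty$ is also smaller than any negative power of $m$. Use this on $|x|\le m^5$, and use $\mathbb E|Y_\beta|^2\le C$ outside. We obtain $\|\varrho-\varrho*\chi_m\|_1\le Cm^{-10}$. Since $\|\nabla\chi_m\|_1\le Cm$,
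$$d_{TV}(Y_\beta,Y_\beta+v)\le C(m|v|+m^{-10}). \tag{2.3}$$

*Adding the noise.* Take $D=\operatorname{diag}(d_p)_{p\in I}$ as in Lemma 2.2, independent of everything else, and put $b_l=n^{-1/2}\sum_{p\in I}d_p\,e(-lp/n)$. Then
$$n^{-1/2}\widehat{T(b)}_I=D,\qquad |b_l|\le n^{-1/2}m^{-4},\qquad |Z_\beta(b)|\le Cm^{-4}.$$
The $Y_\beta$ are independent, so (2.3) gives $d_{TV}(Y,Y+Z(b))\le C/m$.

Let $A=n^{-1/2}\widehat{T(\xi)}_I+B'$. By (2.2), the entries of $\mathcal LY+B'-A$ and of $\mathcal L(Y+Z(b))+B'-A-D$ have $L^2$ norm $O(m^{-18})$. Therefore
$$\mathbb P(s_m(A)\le m^{-9})\le\mathbb P(s_m(A+D)\le3m^{-9})+C/m .$$
Lemma 2.2 finishes the proof. ∎

### 2.3. Proof of Theorem 1.2

Let $2\le M\le n$ and $\delta(p)=\operatorname{dist}(p,n\mathcal R)$. Partition $\{0,\dots,n-1\}$ from left to right. Give the interval starting at $p$ the length
$$\max\big(1,\lfloor\min(M,\delta(p)^{1/(1+2\varepsilon)})\rfloor\big),$$
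and truncate the last one. Each interval is admissible or a singleton. The number of intervals is
$$k\le1+C\sum_p\Big(\frac1M+(1+\delta(p))^{-1/(1+2\varepsilon)}\Big)\le C\Big(\frac nM+Q^2n^{2\varepsilon}\Big).$$

Let $X=n^{-1/2}T(\xi)+B$. By Lemma 2.4, each block $\hat X_I$ has in expectation $O(1)$ singular values at most $M^{-9}$. Apply Lemma 2.1 with $P=\lceil10\log_2M\rceil$. The number of singular values of $E$ exceeding $M^{-9}/2$ is at most $4M^{18}\|E\|_{HS}^2$, which has expectation $O(n/M)$. By Weyl's inequalities,
$$\mathbb E\,\mathcal N(X,M^{-9}/2)\le C(n/M+n^{4\varepsilon})\log^2M .$$
Take $M=\min(n,\lfloor(2\eta)^{-1/9}\rfloor)$ and rename $\varepsilon$. If $M<2$, the claim is trivial. ∎

## 3. The regularized determinant

Let $W$ be standard complex white noise on $[-1,1]$. Define the Gaussian matrix
$$\Gamma_m=\Big(\int_{-1}^1e\Big(\frac{u(p+q)}2\Big)\frac{\sin(\pi(p-q)(1-|u|))}{\pi(p-q)}\,dW(u)\Big)_{0\le p,q<m},$$
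where the fraction means $1-|u|$ when $p=q$. Also put
$$\mathcal A_N(z)=\prod_{i=1}^N\max\big(s_i(T_N-\sqrt Nz),N^{-10}\big).$$

**Proposition 3.1.** *For each $z\in\mathbb C$, the weak limit*
$$\nu_z=\lim_{m\to\infty}\mathbb E\,\nu_{\Gamma_m-z} \tag{3.1}$$
*exists, and $\nu_{X_N-z}\to\nu_z$ in probability. The integral $U(z)=\int\log s\,d\nu_z$ is finite, and*
$$\log\mathcal A_N(z)=\Lambda_N(z)+o_{\mathbb P}(N),\qquad \Lambda_N(z):=\tfrac N2\log N+NU(z). \tag{3.2}$$

*Proof.* The matrix $T(w)$ has bounded rank, so we may ignore it when proving weak convergence.

Partition the frequencies into intervals of fixed length $m$, with one shorter interval. Consider the blocks of $\hat X_N$ containing $\lfloor\theta N\rfloor$ and $\lfloor\theta'N\rfloor$, where $2\theta,2\theta',\theta\pm\theta'\notin\mathbb Z$. By (2.1) and Lindeberg's theorem, they converge jointly to two independent copies of $\Gamma_m$. Indeed, the covariances within a block are Riemann sums, while the pseudo-covariances and cross-covariances tend to zero by summation by parts. Integrating first and second moments over $(\theta,\theta')$ shows that the singular value distribution of the block diagonal part of $\hat X_N-z$ converges in probability to $\mathbb E\nu_{\Gamma_m-z}$.

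Apply Lemma 2.1 with $P=\lceil\log_2m\rceil$. By interlacing and Mirsky's inequality, passing to the block diagonal part changes $\int f\,d\nu_{X_N-z}$ by $O_f(m^{-1}\log^2m)$ in $L^1$, for each $f\in C_c^\infty(\mathbb R)$. The expected second moments of these measures are bounded. This proves the first two claims.

Theorem 1.2 gives $\nu_z([0,\eta))\le C\eta^{1/10}$, so $U(z)$ is finite. With $s_i=s_i(X_N-z)$, it also gives
$$\frac1N\mathbb E\sum_i\log\frac{\max(s_i,\eta)}{\max(s_i,N^{-21/2})}=\frac1N\int_{N^{-21/2}}^\eta\mathbb E\,\mathcal N(X_N-z,s)\frac{ds}s\le C\eta^{1/10}+o(1).$$
Large singular values are controlled by the second moment. Letting $N\to\infty$ and then $\eta\to0$ proves (3.2). ∎

Reversing the columns of $T_N-\zeta$, where $\zeta=\sqrt Nz$, gives the Hankel matrix
$$H(h)=(h_{p+q})_{0\le p,q<N},\qquad h_k=a_{k-N+1}-\zeta\,\mathbf 1_{k=N-1}. \tag{3.3}$$
Put
$$F_i(h)=\det(h_{p+q})_{i\le p,q<N},$$
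so that $F_0=\pm\det(T_N-\zeta)$. We measure how far a number $F$ falls below the expected size by
$$\operatorname{depth}F=\frac{\Lambda_N(z)-\log|F|}N .$$

A minor is bounded by the product of the corresponding number of largest singular values. Hence
$$\text{every minor of $H(h)$ of size $N-k$ has modulus at most }\mathcal A_N(z)N^{10k}. \tag{3.4}$$
In particular, $\operatorname{depth}F_0\ge-o_{\mathbb P}(1)$. It remains to prove the reverse inequality.

## 4. A nearby minor has the right size

**Proposition 4.1.** *There are $C,c>0$, depending only on $\rho$, such that for all $z$, all $\varepsilon>0$ and all integers $g\ge1$,*
$$\limsup_{N\to\infty}\mathbb P\big(\operatorname{depth}F_i(h)\ge\varepsilon\text{ for all }0\le i\le g\big)\le Ce^{-cg}.$$

Reverse the indexing by putting $c_k=h_{2N-2-k}$ and $H_n=(c_{p+q})_{0\le p,q<n}$. Then $\det H_n=F_{N-n}$. Let $\mathscr L$ be the linear functional with $\mathscr L(x^k)=c_k$. For $1\le n\le m\le N$ and $j=m-n$, define
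$$W_n(t_1,\dots,t_j)=\det\Big(\mathscr L\Big(x^{p+q}\prod_{s=1}^j(x-t_s)\Big)\Big)_{0\le p,q<n},\qquad V(m,n)=\max_{|t_s|\le1}|W_n(t)| .$$
The quantity $V(m,n)$ depends only on $c_0,\dots,c_{m+n-2}$, and $V(n,n)=|\det H_n|$.

**Lemma 4.2.** *Whenever the terms are defined, the following hold.*

*(a) $V(m+1,n)\ge V(m,n)$.*

*(b) Conditionally on $c_0,\dots,c_{m+n-1}$, we have $V(m+1,n+1)\ge\rho V(m,n)$ with probability at least $\rho$.*

*(c) For $m>n$, $\;V(m,n)^2\le V(m-1,n)V(m+1,n)+V(m,n-1)V(m,n+1)$.*

*(d) $V(m,n)$ is at most $m^{(m-n)^2}$ times the largest modulus of an $n\times n$ minor of $H_m$. Every $n\times n$ minor of $H_{n+k}$ has modulus at most $V(n+2k,n)$.*

*Proof.* (a) The coefficient of $t_{j+1}^n$ in $W_n(t_1,\dots,t_{j+1})$ is $\pm W_n(t_1,\dots,t_j)$. Apply Cauchy's inequality.

(b) Choose $t$ attaining $V(m,n)$. Then $W_{n+1}(t)$ is affine in $c_{m+n}$, with slope $W_n(t)$. Apply (1.1).

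(c) Let $D_n^{(i)}$ be $W_n$ evaluated at $t_1,\dots,t_{j-1}$ and $i$ copies of $t_j$. In the basis $(x-t_j)^p$, we have $D_n^{(i)}=\det(b_{p+q+i})_{p,q<n}$, where $b_k=\mathscr L\big((x-t_j)^k\prod_{s<j}(x-t_s)\big)$. The Desnanot–Jacobi identity gives
$$(D_n^{(1)})^2=D_n^{(0)}D_n^{(2)}-D_{n+1}^{(0)}D_{n-1}^{(2)}.$$
Take maxima.

(d) Let $\Delta$ be the Vandermonde determinant, and let $s_\lambda$ denote Schur polynomials. Andréief's identity gives
$$W_n(t)=\frac1{n!}\mathscr L^{\otimes n}\Big[\Delta(x)^2\prod_{i,s}(x_i-t_s)\Big],\qquad \frac1{n!}\mathscr L^{\otimes n}[\Delta^2s_\lambda s_\kappa]=\det(c_{\lambda_p+n-p+\kappa_q+n-q})_{p,q=1}^n .$$
The dual Cauchy identity reads $\prod_{i,s}(x_i-t_s)=\sum_\lambda\pm s_\lambda(x)s_{\tilde\lambda}(t)$. Here $\lambda\mapsto\tilde\lambda$ is a bijection from partitions in the $n\times j$ box to partitions in the $j\times n$ box. There are at most $m^j$ terms, and $|s_{\tilde\lambda}(t)|\le m^{j(j-1)/2}$ by Weyl's dimension formula. This proves the first claim.

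For the second, split $2k$ variables into two groups $t,t'$ of size $k$. Up to sign, the $n\times n$ minors of $H_{n+k}$ are the coefficients of $s_{\tilde\lambda}(t)s_{\tilde\kappa}(t')$ in $W_n(t,t')$. Schur polynomials are orthonormal for the Weyl probability measure on the torus. So each coefficient is at most $\max|W_n|$ in modulus. ∎

Inequality (c) yields a maximum principle that moves a good value of $V$ to the diagonal.

**Lemma 4.3.** *Let $A>0$, $1\le\ell<N$ and $g=N-\ell$. Suppose $\phi=\log(A/V)\ge0$ on the triangle $\ell\le n\le m\le N$. Suppose a point of the triangle satisfies $(N-m_0)(n_0-\ell)\ge\theta g^2$, where $\theta>0$. Then for some $n$ with $\ell<n<N$,*
$$\phi(n,n)\le\theta^{-1}\big(\phi(m_0,n_0)+3g^2\big).$$

*Proof.* We may assume $\phi(m_0,n_0)<\infty$. Put
$$\psi(m,n)=\lambda(N-m)(n-\ell)+(m-\ell)^2+(n-\ell)^2,\qquad \lambda=\frac{\phi(m_0,n_0)+3g^2}{\theta g^2}.$$
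The minimum of $\phi-\psi$ on the triangle is at most $-3g^2$. On the sides $m=N$ and $n=\ell$ we have $\phi-\psi\ge-2g^2$, so the minimum is not attained there.

At a minimizer with $m>n$, both coordinate second differences of $\phi$ would be at least $2$. Then (c) would give $V^2\le2e^{-2}V^2$ with $V>0$, which is impossible. So the minimizer is a point $(n,n)$, and there $\phi\le\psi-3g^2\le\lambda g^2$. ∎

*Proof of Proposition 4.1.* We may assume that $g$ is large. Let $k=\lfloor N^\alpha\rfloor$, where $\alpha\in(0,1/4)$ will be chosen in terms of $\rho$. Whp all $|c_l|\le N$, so $\|H_N\|\le N^2$.

*A starting point.* By (3.4) and Lemma 4.2(d), for a suitable absolute constant $C$,
$$\phi=\log\big(\mathcal A_N(z)N^{Ck^2}/V\big)\ge0\qquad\text{on } N-4k\le n\le m\le N.$$
After reversing its columns, $H_{N-2k}$ is a Toeplitz matrix to which Theorem 1.2 applies. So whp it has at most $k$ singular values below $N^{-10}$. By interlacing, the product of its largest $N-3k$ singular values is then at least $\mathcal A_N(z)N^{-Ck}$. By the Cauchy–Binet formula, one of its minors of size $N-3k$ satisfies the same bound, with a larger $C$.

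Lemma 4.2(d) gives $\phi(N-k,N-3k)\le Ck^2\log N$. Lemma 4.3 then gives an $n\in(N-4k,N)$ with
$$\phi(n,n)\le Ck^2\log N. \tag{4.1}$$

*Moving towards $N$.* For each integer $r\in(g,4k]$, start at $(N-r,N-r)$ and make $\lfloor r/4\rfloor$ moves. From $(m,n)$, move to $(m+1,n+1)$ if the event in Lemma 4.2(b) occurs, and to $(m+2,n)$ otherwise. Each move raises $\phi$ by at most $\log(1/\rho)$. Given the past, each move is of the first kind with probability at least $\rho$.

Thus, except with probability $e^{-cr}$, we reach a point with
$$N-m_0\ge r/2,\qquad n_0-(N-r)\ge\rho r/10 .$$
Except with probability $Ce^{-cg}$, this holds for every $r$ in the range. On that event, apply Lemma 4.3 with $\ell=N-r+\lfloor\rho r/20\rfloor$. For every such $r$, it gives an $r'\le(1-\rho/20)r$ with
$$\phi(N-r',N-r')\le C_\rho\big(\phi(N-r,N-r)+r^2\big).$$

Starting from (4.1), after $O_\rho(\log k)$ iterations we reach an $i\le g$ with $\phi(N-i,N-i)\le k^{C_1}\log N$. Here $C_1$ depends only on $\rho$. Choose $\alpha<1/(2C_1)$. Then (3.2) gives $\operatorname{depth}F_i\le o_{\mathbb P}(1)$. ∎

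## 5. An auxiliary differential polynomial

This section is deterministic. Fix an integer $K\ge1$, let $N>2K+1$, and let $h=(h_0,\dots,h_{2N-2})$ be arbitrary. Vectors $v\in\mathbb C^K$ are extended by zeros, and $\mathbf e_0,\mathbf e_1,\dots$ are the standard basis vectors.

### 5.1. Coordinates for the corner of the inverse

Suppose $G=H(h)^{-1}$ exists. Put
$$b=(0,h_0,\dots,h_{N-2})^T,\qquad x=G\mathbf e_0,\qquad y=Gb,$$
$$\gamma(h)=(x_0,\dots,x_{2K},\,y_0,\dots,y_{2K-1})\in\mathbb C^d,\qquad d=4K+1 .$$
For the down shift $Z$, we have $ZH-HZ^T=b\mathbf e_0^T-\mathbf e_0b^T$. Multiplying by $G$ on both sides gives
$$G_{p,q+1}-G_{p+1,q}=y_px_q-x_py_q, \tag{5.1}$$
where entries out of range are zero.

With $\mathsf X(t)=t\sum x_pt^p$ and $\mathsf Y(t)=1-t\sum y_pt^p$, this is the classical Bezoutian formula (see [11]):
$$\sum_{p,q}G_{pq}t^ps^q=\frac{\mathsf X(t)\mathsf Y(s)-\mathsf X(s)\mathsf Y(t)}{t-s}. \tag{5.2}$$
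It expresses the upper left $K\times K$ corner of $G$ as a polynomial $B(\gamma)$ that does not depend on $N$.

**Lemma 5.1.** *Let $2i+1<K$. There are polynomials $\varphi_i,\varphi_{i+1}$ on $\mathbb C^d\times\mathbb C^K$, and polynomial vector fields $\vartheta_j$ on $\mathbb C^d$ for $2i<j<K$, all independent of $N$, with the following properties.*

*(a) $F_k(h+v)/F_0(h)=\varphi_k(\gamma(h),v)$ for $k=i,i+1$.*

*(b) If $v_l=0$ for all $l>j$, then $\vartheta_j\varphi_i(\cdot,v)=2v_j\,\varphi_{i+1}(\cdot,v)$.*

*Proof.* Let $M(v)=(v_{p+q})_{p,q<K}$. For a $K\times K$ matrix $B$, let $\varphi_k(B,v)$ be $(-1)^{k(k-1)/2}$ times the coefficient of $\lambda^k$ in
$$\det\big(I+B\,M(v+\lambda\mathbf e_{k-1})\big).$$
For $k=0$, take $\det(I+BM(v))$. With $B=B(\gamma)$, claim (a) follows by comparing coefficients in the identity $F_0(h+v)=F_0(h)\det(I+BM(v))$.

For invertible $B$, $\varphi_k(B,v)$ equals $\det B$ times the principal minor of $B^{-1}+M(v)$ on the indices $\ge k$. Hence $\varphi_i$ does not depend on $v_l$ for $l<2i$, and $\partial\varphi_i/\partial v_{2i}=\varphi_{i+1}$.

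Let $\mathsf U$ be multiplication by a polynomial $u(t)$, with $u(0)=1$, on $\mathbb C[t]/(t^K)$. It is lower unitriangular, so the same description gives
$$\varphi_i(\mathsf UB\mathsf U^T,v)=\varphi_i(B,v'),\qquad M(v')=\mathsf U^TM(v)\mathsf U,\qquad v'_l=\sum_s(u^2)_s\,v_{l+s}.$$
These are polynomial identities, so they hold for all $B$.

By (5.2), the map $(\mathsf X,\mathsf Y)\mapsto(u\mathsf X,u\mathsf Y)$ acts on $\mathbb C^d$ and sends $B(\gamma)$ to $\mathsf UB(\gamma)\mathsf U^T$. Take $u=1+\eta t^{j-2i}$, and let $\vartheta_j$ be the derivative of this action at $\eta=0$. Then
$$\vartheta_j\varphi_i=2\sum_{l\ge2i}v_{l+j-2i}\,\frac{\partial\varphi_i}{\partial v_l}.$$
Under the hypothesis of (b), only the term $l=2i$ remains. ∎

We need a second chart to control the poles of $\gamma$. Put
$$\kappa=1+x_0=F_0(h+\mathbf e_0)/F_0(h).$$
Replacing $h$ by $h+\mathbf e_0$ changes $G$ to $G-xx^T/\kappa$ and $b$ to $b+\mathbf e_1$. Using (5.1) for $G\mathbf e_1$, we get $\gamma(h+\mathbf e_0)=\Psi(\gamma(h))$, where $\Psi(x,y)=(x',y')$ is given by
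$$x_p'=\frac{x_p}\kappa,\qquad y_p'=\kappa y_p+x_{p+1}-x_py_0-\frac{x_p(y_0+x_1)}\kappa .$$
In particular, $y_0'=(y_0+x_1)/\kappa$ and $\kappa':=1-x_0'=1/\kappa$.

The map $\Psi$ is triangular, and it is an isomorphism from $\{\kappa\ne0\}$ onto $\{\kappa'\ne0\}$. Its Jacobian is
$$\kappa^{-2}\cdot\kappa^{-2K}\cdot\kappa^{-1}\cdot\kappa^{2K-1}=\kappa^{-4}. \tag{5.3}$$
It is essential that this exponent does not depend on $K$.

### 5.2. Applying Demailly's theorem

A *differential polynomial* $P$ on $\mathbb C^d$ is a polynomial, with constant coefficients, in the coordinates of a curve $\gamma(\zeta)$ and finitely many of their derivatives. Write $P[\gamma]$ for the resulting function of $\zeta$.

The next proposition constructs a $P$ with a pole of order at most $5\tau$ in the second chart. It vanishes to order $(s-2)\tau$ wherever $s$ of the given hypersurfaces meet transversally. The use of the canonical divisor of a blow-up follows Silverman's derivation of gcd bounds from Vojta's conjecture [17]. Here Theorem A takes the place of that conjecture.

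**Proposition 5.2.** *Let $p_j$ be polynomials and $\vartheta_j$ polynomial vector fields on $\mathbb C^d$, indexed by the same finite set. For a subset $S$, put $g_S=\det(\vartheta_jp_{j'})_{j,j'\in S}$. There exist an integer $\tau\ge1$, nonzero differential polynomials $P$ and $\tilde P$, a finite set $\mathcal Q$ of nonzero polynomials, and constants $k,C_1,C$, such that the following hold for every holomorphic germ $\gamma$.*

*(a) $\kappa(\gamma)^{-5\tau}P[\gamma]=\tilde P[\Psi\circ\gamma]$ wherever $\kappa(\gamma)\ne0$.*

*(b) If $|S|\ge3$, then wherever $Q(\gamma)\ne0$ for all $Q\in\mathcal Q$,*
$$|P[\gamma]|\,|g_S(\gamma)|^{C_1}\le C(1+|\gamma|)^C\,\Theta^C\max_{j\in S}|p_j(\gamma)|^{\tau(|S|-2)},\qquad \Theta=\max_{Q\in\mathcal Q,\ 0\le l\le k}\Big|\frac{(Q\circ\gamma)^{(l)}}{Q\circ\gamma}\Big| .$$

*Proof.* By resolution of singularities, choose a smooth projective $Y$ and a birational morphism $\pi:Y\to\mathbb P^d$ with two properties:

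- $\Psi\circ\pi$ is a morphism to $\mathbb P^d$;
- every ratio of two nonzero $p_j$ is a morphism to $\mathbb P^1$.

Let $\Omega$ be the standard volume form on $\mathbb C^d$, regarded as a rational form on $Y$. Then $\operatorname{div}\Omega$ is a canonical divisor.

Choose an ample $\mathbb Q$-divisor $A$ on $Y$. Every divisor on $\mathbb C^d$ is principal, so we can arrange that no component of $A$ is the strict transform of a hypersurface of $\mathbb C^d$. After scaling, all coefficients of $A$ lie in $[-1,1]$.

Apply Theorem A with $F=A-\operatorname{div}\Omega$. It gives an integer $\tau\ge1$ and a nonzero rational jet differential $\omega$, of some order $k$, such that
$$\operatorname{ord}_E\omega\ge\tau(\operatorname{ord}_E\Omega-\operatorname{ord}_EA) \tag{5.4}$$
for every prime divisor $E$ of $Y$.

*Proof of (a).* By (5.4), $\omega$ has no pole along any hypersurface of $\mathbb C^d$. So it is a differential polynomial $P$ there. In the second chart, its only possible pole is along $\kappa'=0$. By (5.3), $\Omega$ has order $-4$ along that divisor, so $\omega$ has order at least $-5\tau$. Thus $\kappa'^{5\tau}\omega$ is a differential polynomial $\tilde P$ in the second chart.

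*Proof of (b).* We may assume $g_S\not\equiv0$. Let $E$ be a prime divisor not lying over the hyperplane at infinity, with $\operatorname{ord}_Eg_S=0$. Put $v=\min_{j\in S}\operatorname{ord}_Ep_j\ge0$. We claim that
$$\operatorname{ord}_E\omega\ge\tau(|S|-2)v. \tag{5.5}$$

First suppose $v=0$. If $E$ is exceptional, then $\operatorname{ord}_E\Omega\ge1$. Otherwise $\operatorname{ord}_E\Omega=\operatorname{ord}_EA=0$. In both cases (5.4) gives (5.5).

Now suppose $v\ge1$. Up to sign, $g_S\Omega$ is the wedge product of the $dp_j$, $j\in S$, with the contraction of $\Omega$ by the fields $\vartheta_j$, $j\in S$. That contraction is a polynomial form. Hence $\operatorname{ord}_E\Omega\ge|S|v-1$. By (5.4), $\operatorname{ord}_E\omega\ge\tau(|S|v-2)$, which implies (5.5).

Cover $Y$ by finitely many compact sets, each inside an affine open set on which:

- there are étale coordinates $f_1,\dots,f_d$;
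- one polynomial $p$ among the $p_j$, $j\in S$, makes all ratios $p_j/p$ regular;
- one function $t$ among $1$ and the coordinates of $\mathbb C^d$ makes the ratios of all of these to $t$ regular.

On such an open set, $\operatorname{ord}_Et<0$ if $E$ lies over infinity, and $\operatorname{ord}_Et=0$ otherwise. Only finitely many divisors are not covered by (5.5). Taking integers $C_1$ and then $C_2$ large, we find that
$$\omega\,g_S^{C_1}\,t^{-C_2}\,p^{-\tau(|S|-2)}$$
has no pole along any divisor of the open set, so it is regular. On the compact set, its value on a curve is therefore bounded by a fixed polynomial in the $|f_i^{(l)}|$. The $f_i$ are bounded there, so $|f_i^{(l)}|\le C|f_i^{(l)}/f_i|$.

Let $\mathcal Q$ contain the numerators and denominators of all the $f_i$, for all $S$, and a polynomial off whose zero set $\pi$ is an isomorphism. Then $|f_i^{(l)}/f_i|\le C\Theta^C$, which proves (b). ∎

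**Lemma 5.3.** *Let $h$ depend on $\zeta$ as in (3.3), with arbitrary values of the $a_l$. For $P$ as in Proposition 5.2, the function $F_0(h)^{5\tau}P[\gamma(h)]$ is a polynomial in $\zeta$.*

*Proof.* Treat all the $h_l$ as indeterminates, with $d/d\zeta=-\partial/\partial h_{N-1}$. Since $F_0(h+\mathbf e_0)=F_0+F_1$, Proposition 5.2(a) gives
$$F_0^{5\tau}P[\gamma(h)]=(F_0+F_1)^{5\tau}\tilde P[\gamma(h+\mathbf e_0)].$$
The left side has a power of $F_0$ as denominator, and the right side a power of $F_0+F_1$. So it suffices to show that $F_0$ and $F_1$ are coprime.

A common factor of $F_i$ and $F_{i+1}$ involves neither $h_{2i}$ nor $h_{2i+1}$. It therefore divides the coefficient of $h_{2i+1}^2$ in $F_i$, which is $-F_{i+2}$. By induction, a common factor of $F_0$ and $F_1$ divides $F_N=1$. ∎

## 6. The random curve satisfies no fixed differential equation

Keep $K$ fixed, and call an index $l$ *special* if $\operatorname{dist}(l,\{-N,0,N\})\le2K+1$. Suppose that the special entries $a_l$, listed by their offsets from $-N$, $0$ and $N$, have fixed values independent of $N$. The other entries remain $\xi_l+w_l$. Define $h$ by (3.3), and regard $\gamma=\gamma(h)$ as a rational function of $\zeta$.

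**Lemma 6.1.** *For every nonzero differential polynomial $P$, the function $P[\gamma]$ is bounded at $\zeta=\infty$. There is an integer $\nu$, independent of $N$, such that whp the coefficient of $\zeta^{-\nu}$ in its expansion at infinity has modulus at least $1/N$.*

*Proof.* With $\mathsf J$ the reversal matrix, $G=(T_N^T-\zeta)^{-1}\mathsf J$. So each coordinate of $\gamma$ has an expansion
$$\gamma_\alpha=-\sum_{m\ge1}Z_{\alpha,m}\,\zeta^{-m-\epsilon_\alpha},$$
where $\epsilon_\alpha=1$ if $\gamma_\alpha=x_p$, and $\epsilon_\alpha=0$ if $\gamma_\alpha=y_p$. This proves boundedness.

The coefficient $Z_{\alpha,m}$ is the sum of $a_{l_1}\cdots a_{l_m}$ over certain walks with steps $l_1,\dots,l_m\in(-N,N)$. The walks start at $p$, have all intermediate positions in $[0,N-1]$, and end at $\epsilon_\alpha N-1$. Thus the steps sum to $\sigma_\alpha=\epsilon_\alpha N-1-p$. For large $N$, the $\sigma_\alpha$ are distinct. Each $Z_{\alpha,1}$ is a special entry, so it is fixed.

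*A nonzero coefficient.* Regard the $Z_{\alpha,m}$ with $m\ge2$ as indeterminates. Choosing finitely many of them to be nonzero, we can give $\gamma$ any prescribed finite jet at $\zeta=1$. Hence some coefficient $\Phi$ of the series $P[\gamma]$ is a nonzero polynomial in these indeterminates. This polynomial does not depend on $N$. If it is constant, we are done.

Otherwise give $Z_{\alpha,m}$ weight $m$, and let $D$ be the largest weight of a monomial of $\Phi$. As a polynomial in the non-special entries, $\Phi$ has degree at most $D$. Among its monomials of weight $D$, choose one with the fewest factors:
$$c\,Z_{\alpha_1,m_1}\cdots Z_{\alpha_s,m_s},\qquad c\ne0 .$$

*Many disjoint monomials in the entries.* For each $k\le s$, choose $m_k-1$ positive real numbers with sum less than one. Choose them so that all these numbers, together with $1$, are linearly independent over $\mathbb Q$. Let $I_k$ consist of $\lfloor tN\rfloor$ for the numbers $t$ chosen for $k$, and one further index that makes the sum equal to $\sigma_{\alpha_k}$.

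For large $N$, all these indices are distinct and non-special. With the further index placed last, $I_k$ is the list of steps of a walk contributing to $Z_{\alpha_k,m_k}$. By linear independence, a subset of $I=\bigcup I_k$ whose sum equals some $\sigma_\alpha$ must be a union of the sets $I_k$.

A monomial of $\Phi$ that produces $\prod_{l\in I}a_l$ must therefore have weight $D$ and at most $s$ factors. By minimality it has exactly $s$ factors, each using one $I_k$. The size and sum of $I_k$ identify that factor, so the monomial is the chosen one. Hence the coefficient of $\prod_{l\in I}a_l$ in $\Phi$ is $c$ times a positive integer.

For any fixed $R$, repeat this construction with new linearly independent numbers. For large $N$, we obtain $R$ such monomials on disjoint sets of entries.

*Anti-concentration.* Realize each non-special entry as
$$a_l=\tfrac12(a_l'+a_l'')+\tfrac12s_l(a_l'-a_l''),$$
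with independent copies $a_l',a_l''$ and independent uniform signs $s_l$. Condition on the copies and reduce using $s_l^2=1$. The coefficient of $\prod_{l\in I}s_l$ has modulus at least $|c|\prod_{l\in I}|a_l'-a_l''|/2$.

By (1.1), this is at least $|c|(\rho/2)^D$ with probability at least $\rho^D$, independently for the $R$ sets $I$. Apply Theorem B to a fixed multiple of the real or imaginary part of $\Phi$. It shows that $\limsup_N\mathbb P(|\Phi|<1/N)$ is bounded by a quantity tending to zero as $R\to\infty$. ∎

From now on, $\sigma$ is the uniform probability measure on a fixed disc centred at $0$, and $\log^-t=\max(0,-\log t)$.

**Lemma 6.2.** *In the same setting, let $P$ and $\tau$ be as in Proposition 5.2. Then whp*
$$\int\log^-\big|P[\gamma](\sqrt Nz)\big|\,d\sigma(z)\le C_0\tau N,$$
*where $C_0$ depends only on the disc and on $w$.*

*Proof.* Let $\chi(z)=\det(z-X_N)$. By Lemmas 5.3 and 6.1,
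$$\Pi(z)=\chi(z)^{5\tau}P[\gamma](\sqrt Nz)$$
is a polynomial of degree at most $5\tau N$.

By the law of large numbers, whp $\|X_N\|_{HS}^2\le CN$, with $C$ depending only on $w$. Then $|\chi|\le C^N$ on the disc, by the arithmetic–geometric mean inequality. Also, any fixed number of coefficients in the expansion of $z^{5\tau N}/\chi^{5\tau}$ at infinity are $N^{O(1)}$.

By Lemma 6.1, whp one of the coefficients of $z^{5\tau N-l}$, $0\le l\le\nu$, in $\Pi$ is therefore at least $N^{-O(1)}$ in modulus. That coefficient is at most $\binom{5\tau N}lM(\Pi)$, where $M$ is the Mahler measure. Hence $M(\Pi)\ge N^{-O(1)}$.

Now write
$$|\Pi(z)|=M(\Pi)\prod_{\Pi(\alpha)=0}\frac{|z-\alpha|}{\max(1,|\alpha|)}.$$
For each factor, the $\sigma$-integral of $\log^-$ is bounded uniformly in $\alpha$. So $\int\log^-|\Pi|\,d\sigma\le C\tau N+O(\log N)$. Dividing by $\chi^{5\tau}$ adds at most $C\tau N$. ∎

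## 7. Proof of Theorem 1.1

Let $z$ be random with law $\sigma$, independent of the entries. By dominated convergence, (3.2) and Proposition 4.1 remain valid for this random $z$. We restrict $N$ to one residue class modulo the period of $w$, which loses no generality.

### 7.1. The last rows

**Proposition 7.1.** *For every $i\ge0$ and $\delta>0$,*
$$\lim_{\varepsilon\downarrow0}\ \limsup_{N\to\infty}\ \mathbb P\big(\operatorname{depth}F_i(h)\ge\delta,\ \operatorname{depth}F_{i+1}(h)\le\varepsilon\big)=0 .$$

*Proof.* Call this probability $\pi_N(\varepsilon)$, and assume $\varepsilon<\delta/2$. Fix integers $g>2i+1$ and $r\ge1$, and put $K=g+r$.

**Step 1: a reference matrix.** Let $u$ be an independent standard Gaussian vector in $\mathbb C^g$. Put $h^*=h+u$, $\gamma=\gamma(h^*)$, and
$$\mathcal G=\big\{|\operatorname{depth}F_0(h^*)|\le\varepsilon,\ \ |\gamma|\le e^{3\varepsilon N}\big\}.$$

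As a polynomial in $u$, $F_0(h+u)$ has degree at most $g$. Its constant term is $F_0(h)$, and the coefficient of $u_{k-1}^k$ is $\pm F_k(h)$ for $1\le k\le g$. By compactness of the set of such polynomials with largest coefficient of modulus one, whp
$$|F_0(h^*)|\ge N^{-1}\max_{k\le g}|F_k(h)|.$$

Expanding in $u$ and using (3.4), all minors of $H(h^*)$ of sizes $N$ and $N-1$ have depth at least $-o_{\mathbb P}(1)$, uniformly. Proposition 4.1 and Cramer's rule now give
$$\limsup_N\mathbb P(\mathcal G^c)\le Ce^{-cg}. \tag{7.1}$$

**Step 2: resampling.** For $g\le j<K$, obtain $h^{(j)}$ from $h$ by independently resampling $h_0,\dots,h_j$. Put $v^{(j)}=h^{(j)}-h^*$, which is supported on $\{0,\dots,j\}$. Define
$$S=\big\{j:\ v^{(j)}_j\ne0,\ \ \operatorname{depth}F_i(h^{(j)})\ge\delta,\ \ \operatorname{depth}F_{i+1}(h^{(j)})\le\varepsilon\big\}.$$
The pair $(h^{(j)},z)$ has the law of $(h,z)$, and it is independent of $h^*_j=h_j$. By (1.1),
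$$\mathbb E|S|\ge\rho\,r\,\pi_N(\varepsilon). \tag{7.2}$$

**Step 3: a bound that does not depend on $r$.** Let $\mathcal C$ be the finite vector consisting of the special entries, $u$, and the resampled entries. Its law does not depend on $N$. Condition on a value of $\mathcal C$. The vectors $v^{(j)}$ are then fixed, and $h^*$ is in the setting of §6.

Apply Proposition 5.2 to $p_j=\varphi_i(\cdot,v^{(j)})$ and the fields $\vartheta_j$ of Lemma 5.1. The resulting $P$, $\tau$ and $\mathcal Q$ do not depend on $N$ or $\varepsilon$. By Lemma 5.1(b), the matrix $(\vartheta_jp_{j'})$ is triangular, and
$$g_S=\prod_{j\in S}2v^{(j)}_j\,\varphi_{i+1}(\cdot,v^{(j)}).$$
On $\mathcal G$, Lemma 5.1(a) therefore gives
$$\max_{j\in S}|p_j(\gamma)|\le e^{-\delta N/2},\qquad |g_S(\gamma)|\ge c'e^{-2r\varepsilon N}.$$
Here and below, primed constants may depend on $\mathcal C$, but not on $N$ or $\varepsilon$.

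By Lemma 6.1, whp every $Q\circ\gamma$ with $Q\in\mathcal Q$ is a nonzero rational function. It has $O(N)$ zeros and poles, and whp $\zeta=\sqrt Nz$ is at distance at least $1/N$ from all of them. Then $\Theta\le N^{C'}$.

So, outside an event of probability $o(1)$, Proposition 5.2(b) shows that on $\mathcal G\cap\{|S|\ge3\}$,
$$\log|P[\gamma](\sqrt Nz)|\le-\tfrac12\tau\delta(|S|-2)N+C'\varepsilon N+C'\log N .$$
Integrate in $z$, and use Lemma 6.2 and $|S|\le r$. The factor $\tau$ cancels, and we get
$$\limsup_{\varepsilon\downarrow0}\ \limsup_N\ \mathbb E\big[|S|\mathbf 1_{\mathcal G}\mid\mathcal C\big]\le2+2C_0/\delta .$$
Since $|S|\le r$, the reverse Fatou lemma removes the conditioning.

Combining this with (7.1) and (7.2),
$$\rho\,\limsup_{\varepsilon\downarrow0}\ \limsup_N\pi_N(\varepsilon)\le\frac{2+2C_0/\delta}r+Ce^{-cg}.$$
The constant $C_0$ does not depend on $r$ or $g$. Let both tend to infinity. ∎

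### 7.2. Convergence

Fix $\delta_0>0$ and an integer $g\ge1$. By Proposition 7.1, choose successively $\delta_0\ge\delta_1\ge\dots\ge\delta_g>0$ such that
$$\limsup_N\mathbb P\big(\operatorname{depth}F_i\ge\delta_i,\ \operatorname{depth}F_{i+1}\le\delta_{i+1}\big)\le g^{-2}\qquad(0\le i<g).$$
If $\operatorname{depth}F_0\ge\delta_0$ and none of these events occurs, then $\operatorname{depth}F_i\ge\delta_g$ for all $i\le g$. By Proposition 4.1,
$$\limsup_N\mathbb P(\operatorname{depth}F_0\ge\delta_0)\le g^{-1}+Ce^{-cg}.$$
Let $g\to\infty$. Together with (3.4), this shows that
$$L_N(z):=N^{-1}\log|\det(X_N-z)|\longrightarrow U(z)$$
in probability, jointly in the entries and $z$.

Schur's inequality gives
$$\mathbb E\int|\lambda|^2d\mu_{X_N}\le N^{-1}\mathbb E\|X_N\|_{HS}^2\le C. \tag{7.3}$$
Since $L_N(z)=\int\log|z-\lambda|\,d\mu_{X_N}(\lambda)$, it follows that $\mathbb E\int L_N^2\,d\sigma\le C$. Hence $\mathbb E\int|L_N-U|\,d\sigma\to0$, for every disc. For $f\in C_c^\infty(\mathbb C)$ we conclude that
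$$\int f\,d\mu_{X_N}=\frac1{2\pi}\int\Delta f\cdot L_N\longrightarrow\frac1{2\pi}\int\Delta f\cdot U$$
in probability. Thus $\mu=\Delta U/2\pi$ is a positive measure. By (7.3), it has mass one and the convergence is weak. By (3.1), it does not depend on $\xi$ or $w$.

### 7.3. Properties of the limit

The law of $\Gamma_m$ is invariant under multiplication by complex numbers of modulus one. So $U$ is radial, and $\mu$ is rotation invariant.

For the remaining claims, take $w=0$ and $\xi$ standard complex Gaussian. We use the decomposition of a Toeplitz matrix into a circulant and a skew-circulant part, as in [3]. The circulant part has entries $(a_l+a_{l-N})/2$ for $1\le l<N$, and we split $a_0$ into two independent Gaussians of variance $1/2$.

This writes $X_N=\mathsf C+\mathsf S$ with independent summands. Each Fourier eigenvalue of $\mathsf C$ is distributed as a complex Gaussian $g_0$ of variance $1/2$. The law of $\mathsf S$ is invariant under multiplication by complex numbers of modulus one. Since $t\mapsto\log|\det(\mathsf C+t\mathsf S-z)|$ is subharmonic, $\mathbb EL_N(z)\ge\mathbb E\log|g_0-z|$. Jensen's inequality gives an upper bound. In the limit, for almost every $z$,
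$$\log|z|<\mathbb E\log\max(|g_0|,|z|)\le U(z)\le\tfrac12\log(1+|z|^2).$$

Thus $U$ is essentially bounded on compact sets, so $\mu$ has no atoms. If $\mu$ had compact support, then $U(z)=\log|z|+c$ for almost all large $z$. The upper bound would force $c\le0$, contradicting the strict lower bound. This completes the proof of Theorem 1.1. ∎
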